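\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RG}{\mathbb{R}_{\mathcal{G}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Ax--Schanuel for the Gamma function]{Ax--Schanuel and local definability for the Gamma function}
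\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Ax--Schanuel theorem for Euler's Gamma function, together with all its derivatives and the exponential function. The arguments are arbitrary holomorphic functions, and the only exceptions are those forced by the translation, reflection and multiplication formulas. We deduce that the differentially algebraic functions locally definable from $\Gamma$ are, generically, those locally definable from $\exp$. We also obtain an explicit function showing that deramification is missing from Wilkie's description of local definability. The proof shows that an unexpected relation is carried by an implicitly defined curve, and then uses o-minimality and blow-ups to show that this curve is algebraic.
\end{abstract}

\maketitle

\section{Introduction}

To decide whether one holomorphic function is definable from another, one usually needs to know all the functional relations which the latter satisfies. Wilkie \cite{Wil08} showed that, near a generic point, local definability reduces to composition, differentiation, Schwarz reflection and implicit functions. An Ax--Schanuel theorem then controls what these operations can produce; see for example \cite{JKS16}. Jones, Kirby, Le Gal and Servi \cite{JKLS19} showed that further operations are needed at non-generic points. For one of their examples they used Ax's theorem on the exponential function \cite{Ax71}. For the others they needed functions with almost no relations at all. They obtained these \emph{strongly transcendental} functions by Baire category, and pointed out the difficulty of finding natural examples.

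The obvious candidate for a natural function with few relations is Euler's $\Gamma$, which by H\"older's theorem \cite{Hol87} satisfies no algebraic differential equation. For that very reason the usual proofs of Ax--Schanuel theorems, which start from a differential equation, do not apply to it. In this paper we prove the Ax--Schanuel theorem for $\Gamma$. In its simplest form it says that
\[
\trdeg_{\C}\C\bigl(z_1,\dots,z_n,\Gamma(z_1),\dots,\Gamma(z_n)\bigr)\ge n+1
\]
for any nonconstant holomorphic functions $z_1,\dots,z_n$, no two of which satisfy an affine relation with rational coefficients. Theorem A in Section \ref{sec:main} includes derivatives and exponentials, and identifies the exceptions exactly. Theorems B and C apply it to local definability.

The earlier results known to us restrict the arguments $z_i$. Difference Galois theory \cite{HS08} treats translates $\Gamma(z+c_i)$. Di Vizio and Pellarin \cite{DVP25} prove a differential Ax--Lindemann--Weierstrass theorem, over the field of periodic functions, in which the $c_i$ may be algebraic over that field. Eterovi\'c, Padgett and Zhao \cite{EPZ25} classify the bialgebraic varieties of $\Gamma$. In Theorem A the arguments are unrestricted, and may themselves be defined implicitly from $\Gamma$.

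\medskip

The proof of Theorem A has three steps. The first is formal, and uses differential forms as in \cite{Ax71}. We show that a minimal relation is rigid: it holds on a curve, and this curve is implicitly defined from the functions in the relation. Moreover, the existence of a relation is unaffected if we change these functions by differentially algebraic ones. So the same curve has many different implicit definitions.

The second step shows that the curve is algebraic. In each direction at infinity we use the reflection formula to choose a definition in which Stirling's expansion is valid. We would like to conclude with the definable Chow theorem \cite{PS09}, but the functions involved are not o-minimal near the imaginary axis. We get round this by running the blow-up and preparation argument of \cite{DvdD88,vdDS00} in a ring of holomorphic germs which are definable only on one side of a given direction.

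The third step treats algebraic arguments, by comparing two sums of Stirling's series. The use of the Stokes phenomenon to prove independence goes back to Ramis; see \cite{RSS07} for an instance in o-minimality.

\medskip

Section \ref{sec:main} contains the statements and the formalism of contact forms. The three steps are carried out in Sections \ref{sec:rigid}, \ref{sec:alg} and \ref{sec:stokes}. Theorems B and C are proved in Section \ref{sec:def}.

\section{Main definitions and results}\label{sec:main}

Let $U\subseteq\C^d$ be a connected open set, with coordinates $t_1,\dots,t_d$. For a tuple $z$ of holomorphic functions on $U$, we write $\rk(z)$ for the generic rank of its Jacobian matrix. Definability is always with parameters.

\begin{defn}\label{def:res}
A finite family of nonconstant holomorphic functions on $U$ is \textbf{resonant} if some subfamily can be written as
\[
z_j=a_j\zeta+r_j,\qquad a_j\in\Z\setminus\{0\},\quad r_j\in\Q,
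\]
for a single function $\zeta$, in such a way that the indicator functions $\mathbf 1_{A_j}$ of the progressions $A_j=\{x\in\C:\ a_jx+r_j\in\Z\}$ are linearly dependent.
\end{defn}

For example, $(z,z+1)$, $(z,1-z)$ and $(z,z+\frac12,2z)$ are resonant, whereas $(z,z+\frac12)$ and $(z,2z)$ are not.

\begin{thmA}[Ax--Schanuel]
Let $z_1,\dots,z_n$ be a nonresonant family of nonconstant holomorphic functions on $U$. Let $w_1,\dots,w_m$ be holomorphic on $U$ and $\Q$-linearly independent modulo $\C$. Then for every $k\ge0$,
\[
\trdeg_{\C}\C\bigl(z_i,\ \Gamma(z_i),\dots,\Gamma^{(k)}(z_i),\ w_j,\ e^{w_j}:\ i\le n,\ j\le m\bigr)\ \ge\ n(k+1)+m+\rk(z,w).
\]
If instead $z_1,\dots,z_n$ is resonant, then the inequality fails for $m=0$ and all large $k$.
\end{thmA}

\begin{rem}
In a resonant family, two of the progressions must meet. So the case $k=m=0$ has the following geometric consequence. Let $V\subseteq\C^{2n}$ be an algebraic variety, and let $X$ be an irreducible component of the intersection of $V$ with the graph of $(\Gamma,\dots,\Gamma)$. Suppose that $\dim X>\dim V-n$. Then on $X$ either some $z_i$ is constant, or some pair $(z_i,z_j)$ with $i\ne j$ lies on a line of nonzero rational slope through a point of $\Z^2$.
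\end{rem}

For the applications we use the terminology of \cite{JKLS19}. Given a family $\mathcal A$ of holomorphic functions, $\R_{\mathcal A\upharpoonright}$ is the real field expanded by their restrictions to relatively compact rational boxes. The stalk $\mathcal C_a$ consists of the germs at $a$ obtained from $\mathcal A$ and polynomials by Schwarz reflection, composition, partial derivatives, implicit functions and monomial division. The last operation sends a germ $F$ at $a$, vanishing on $z_n=a_n$, to $F/(z_n-a_n)$. Deramification sends $g(z)=f(z^p)$ to $f$.

\begin{thmB}[Differentially algebraic functions]
Let $f$ be a differentially algebraic holomorphic function of one variable. Then $f$ is definable on some nonempty open set in $\R_{\{\Gamma\}\upharpoonright}$ if and only if it is definable on some nonempty open set in $\R_{\{\exp\}\upharpoonright}$.
\end{thmB}

The next result makes \cite[Theorem B]{JKLS19} explicit.

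\begin{thmC}[Deramification]
Let $g(z)=\Gamma(1+z^2)$ on the unit disc, and let $\mathcal A=\{g\}$. The germ at $0$ of $\Gamma(1+z)$, which is a deramification of $g$, does not belong to $\mathcal C_0$.
\end{thmC}

\medskip

In the rest of this section we translate Theorem A into linear algebra. Let $\M$ be the field of meromorphic functions on $U$, and let $\dd:\M\to\Omega$ be the universal $\C$-derivation. Thus functions are algebraically independent over $\C$ exactly when their differentials are linearly independent. For a subfield $K\supseteq\C$, the map $\Omega_{K/\C}\otimes_K\M\to\Omega$ is injective. So linear relations among forms can be tested over any subfield over which the forms are defined.

\begin{defn}
For a meromorphic function $f$ of one variable and a nonconstant holomorphic argument $z$, the \textbf{contact forms} are
\[
\omega_l(f,z)=\dd\bigl(f^{(l)}(z)\bigr)-f^{(l+1)}(z)\,\dd z\in\Omega\qquad(l\ge0).
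\]
A finite family of pairs $(f_i,z_i)$ is \textbf{dependent} if the forms $\omega_l(f_i,z_i)$, for all $i$ and $l$, are linearly dependent over $\M$. It is a \textbf{circuit} if, in addition, no proper subfamily is dependent.
\end{defn}

A derivation $\partial$ is a linear functional on differentials. It also acts on them by the Lie derivative $L_\partial(a\,\dd b)=\partial a\,\dd b+a\,\dd(\partial b)$. If $\partial$ annihilates all the $\omega_l(f,z)$, as each $\partial/\partial t_a$ does, then a direct computation gives
\begin{equation}\label{eq:lie}
L_\partial\,\omega_l(f,z)=(\partial z)\,\omega_{l+1}(f,z).
\end{equation}

Fix a constant vector field $\partial$ which kills none of the finitely many arguments under consideration. Through $L_\partial$, the space $\Omega$ is a module over the Ore domain $\mathcal R=\M[\partial]$. By \eqref{eq:lie}, a family is dependent if and only if the forms $\omega_0(f_i,z_i)$ are $\mathcal R$-linearly dependent. As over any Ore domain, the torsion elements form a submodule. Linear independence is unaffected by adding torsion elements to the given forms, or by applying nonzero operators to them. If $f$ is differentially algebraic, then $\omega_0(f,z)$ is torsion, since all the $\omega_l(f,z)$ lie in a finite-dimensional space.

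We shall mostly replace $\Gamma$ by one of the two functions
\[
\phi_+(z)=(\log\Gamma)''(z),\qquad \phi_-(z)=-\phi_+(1-z)=-\phi_+(-z)+z^{-2}.
\]
The poles of $\phi_+$ are $0,-1,-2,\dots$, and those of $\phi_-$ are $1,2,3,\dots$. By the reflection formula,
\begin{equation}\label{eq:jump}
\phi_+-\phi_-=h,\qquad\text{where }h(z)=\pi^2/\sin^2\pi z.
\end{equation}

\begin{lem}\label{lem:versions}
Let $\epsilon\in\{+,-\}^n$. The family $(\Gamma,z_i)_{i\le n}$ is dependent if and only if $(\phi_{\epsilon_i},z_i)_{i\le n}$ is dependent. Consequently, one is a circuit if and only if the other is.
\end{lem}
\begin{proof}
The form $\omega_0(\phi_+,z)$ is obtained from $\omega_0(\Gamma,z)$ by an operator of order two. It differs from $\omega_0(\phi_-,z)$ by the torsion element $\omega_0(h,z)$.
\end{proof}

\begin{lem}\label{lem:gauss}
In the notation of Definition \ref{def:res}, suppose that $\sum e_j\mathbf 1_{A_j}=0$ with $e_j\in\Z$. Then there are $c\in\C$ and a rational function $R$ such that
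\[
\prod_j\Gamma(z_j)^{e_j\sgn a_j}=e^{c\zeta}R(\zeta,e^{\pi\ii\zeta}).
\]
\end{lem}
\begin{proof}
If $a_j<0$, use $\Gamma(z_j)^{-1}=\Gamma(1-z_j)\sin(\pi z_j)/\pi$, and note that $1-z_j$ gives the same progression as $z_j$. So we may assume that all $a_j>0$. By the multiplication formula, $\Gamma(z_j)$ equals $\prod_x\Gamma(\zeta-x)$ up to a constant and an exponential factor, where $x$ runs over representatives of $A_j/\Z$. Changing a representative introduces a rational factor. Hence all the Gamma factors cancel.
\end{proof}

The main work is to prove the following converse.

\begin{prop}\label{prop:main}
If $(\Gamma,z_i)_{i\le n}$ is dependent, then $z_1,\dots,z_n$ is resonant.
\end{prop}

\begin{proof}[Proof of Theorem A from Proposition \ref{prop:main}]
Let $\eta(w)=e^{-w}\dd(e^w)-\dd w$. These forms are killed by every $L_{\partial/\partial t_a}$. The $\eta(w_j)$ are linearly independent over $\M$, by \cite[proof of Theorem 3]{Ax71}. Their span is a torsion module. By Proposition \ref{prop:main}, the span of the $\omega_l(\Gamma,z_i)$ is a free module, so these two spans meet trivially.

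Thus the $\eta(w_j)$ and the $\omega_l(\Gamma,z_i)$ with $l\le k$ are $n(k+1)+m$ independent forms, all annihilated by the $\partial/\partial t_a$. We can therefore add $\rk(z,w)$ of the forms $\dd z_i,\dd w_j$ and keep independence. All these forms lie in the span of the differentials of the field in the statement. This proves the inequality.

Suppose now that the family is resonant, with a relation $\sum e_j\mathbf 1_{A_j}=0$ in which $e_1\ne0$. Differentiate the identity of Lemma \ref{lem:gauss} logarithmically with respect to $\zeta$, up to $k$ times. We find that $\Gamma'(z_1),\dots,\Gamma^{(k)}(z_1)$ lie in the field generated by $z$, $e^{\pi\ii\zeta}$, $\Gamma(z_1)$ and the $\Gamma^{(l)}(z_j)$ with $j\neq1$ and $l\le k$. This field has transcendence degree at most $n+2+(n-1)(k+1)$, which is less than $n(k+1)$ for large $k$.
\end{proof}

\section{Rigidity}\label{sec:rigid}

We show here that a circuit is carried by a curve which is implicitly defined from its own functions. Nothing specific to $\Gamma$ is used until the last statement.

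Let $(f_i,z_i)_{i\le n}$ be a circuit. Write $\omega_{i,l}=\omega_l(f_i,z_i)$, and let $K$ be the field generated over $\C$ by all the $z_i$ and $f_i^{(l)}(z_i)$.

\begin{lem}\label{lem:rigid}
If a $\C$-derivation $\partial$ of $K$ annihilates all the $\omega_{i,l}$ and $\partial z_1=0$, then $\partial=0$.
\end{lem}
\begin{proof}
If $\partial\ne0$, then $\partial z_j\ne0$ for some $j$. Consider the space of relations, that is, of finitely supported families $(c_{i,l})$ in $K$ with $\sum c_{i,l}\omega_{i,l}=0$. By \eqref{eq:lie}, it is stable under the map
\[
\nabla:\ (c_{i,l})\longmapsto\bigl(\partial c_{i,l}+(\partial z_i)\,c_{i,l-1}\bigr),\qquad\text{where }c_{i,-1}=0.
\]
Take a nonzero relation $c$. Its $j$-th block $(c_{j,l})_l$ is nonzero, because the family is a circuit. The $j$-th blocks of $c,\nabla c,\nabla^2c,\dots$ have strictly increasing length, so they are linearly independent. The first blocks have bounded length, since $\partial z_1=0$. Hence some nonzero linear combination of these relations has first block zero. This contradicts minimality.
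\end{proof}

By duality, each $\dd z_i$ is a multiple of $\dd z_1$ modulo the contact forms. Applying the $\partial/\partial t_a$ gives $\rk(z)=1$. So, after shrinking $U$, the image of $z=(z_1,\dots,z_n)$ is a smooth connected curve $S\subseteq\C^n$, and we regard the $z_i$ as the coordinate functions on $S$.

By a \textbf{term} in $f=(f_1,\dots,f_n)$ we mean a function of $Z=(Z_1,\dots,Z_n)$ which is a polynomial in the $Z_i$ and the $f_i^{(l)}(Z_i)$.

\begin{lem}\label{lem:implicit}
There are terms $F_2,\dots,F_n$ vanishing on $S$ such that the term $G=\det(\partial F_a/\partial Z_i)_{a,i\ge2}$ does not vanish identically on $S$.
\end{lem}
\begin{proof}
Otherwise there is a nonzero $\xi\in K^n$, with $\xi_1=0$, such that $\sum_i\xi_i\,\frac{\partial F}{\partial Z_i}(z)=0$ for every term $F$ vanishing on $S$. Then the rules $\partial z_i=\xi_i$ and $\partial\bigl(f_i^{(l)}(z_i)\bigr)=f_i^{(l+1)}(z_i)\,\xi_i$ respect all polynomial relations among the generators of $K$. They define a derivation contradicting Lemma \ref{lem:rigid}.
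\end{proof}

\begin{prop}\label{prop:curve}
Let $(\Gamma,z_i)_{i\le n}$ be a circuit. Then $S$ lies in a closed irreducible analytic curve $C\subseteq\C^n$ with the following property. There is a dense subset $C^\circ\subseteq C$, on which no coordinate is an integer, such that for every $\epsilon\in\{+,-\}^n$ there are terms $F^\epsilon_2,\dots,F^\epsilon_n$ in $(\phi_{\epsilon_1},\dots,\phi_{\epsilon_n})$ which vanish on $C^\circ$, and whose Jacobian determinant $G^\epsilon$ in $Z_2,\dots,Z_n$ vanishes nowhere on $C^\circ$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:versions}, we may apply Lemma \ref{lem:implicit} for each $\epsilon$. Multiplying the $F^\epsilon_a$ by powers of the $\sin\pi Z_i$ makes them entire. Their common zero set is a smooth curve near a generic point of $S$. So it has an irreducible component of dimension one containing $S$. Two closed irreducible curves which contain $S$ are equal, so this component $C$ does not depend on $\epsilon$. The coordinates are nonconstant on $C$, and no $G^\epsilon$ vanishes identically on it. We obtain $C^\circ$ by removing a countable set.
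\end{proof}

\section{Algebraicity}\label{sec:alg}

In this section we prove the following.

\begin{prop}\label{prop:alg}
The curve $C$ of Proposition \ref{prop:curve} is algebraic.
\end{prop}

We will show that $C$ has only finitely many limit points at infinity. Recall that $\phi_+$ and $\phi_-$ have the same asymptotic expansion
\[
\hat\phi(z)=\frac1z+\frac1{2z^2}+\sum_{k\ge1}\frac{B_{2k}}{z^{2k+1}}
\]
at infinity. It is valid for $\phi_\pm$ in the sector $|\arg(\pm z)|<\pi-\delta$, for any $\delta>0$, and can be differentiated term by term. Our input from o-minimality is as follows.

\begin{fact}\label{fact:RG}
There is a polynomially bounded o-minimal expansion $\RG$ of $\R_{\mathrm{an}}$ in which, for each $\alpha<\pi/2$, the restriction of $\phi_\pm$ to $\{|z|>1,\ |\arg(\pm z)|<\alpha\}$ is definable.
\end{fact}

Here $\RG$ is the real field with multisummable series of van den Dries and Speissegger \cite{vdDS00}. Padgett and Speissegger \cite{PS25} show that it defines, on these sectors of the right half-plane, the Stirling function $\mu(z)=\log\Gamma(z)-(z-\frac12)\log z+z-\frac12\log2\pi$. The fact follows, since $\phi_+=1/z+1/(2z^2)+\mu''$.

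No such statement holds on a sector around the imaginary axis. Otherwise conjugation and \eqref{eq:jump} would make the periodic function $h$ definable there. We therefore work with germs which need only be definable after a small rotation, \emph{in the same sense in every variable}.

\begin{defn}
For $\theta\in\R^r$, $m\ge0$ and $0<\rho<1$, let $D(\theta,\rho)$ be the convex set
\[
\{(x,y)\in\C^r\times\C^m:\ 0<|x_i|<\rho,\ |\arg x_i-\theta_i|<\rho,\ |y_j|<\rho\text{ for all }i,j\}.
\]
Let $\mathcal S_{\theta,m}$ be the ring of germs, as $\rho\to0$, of holomorphic functions $F$ on $D(\theta,\rho)$ such that:
\begin{enumerate}
\item[(S1)] $F$ and each of its partial derivatives is bounded;
\item[(S2)] for each $\delta\in(0,\rho)^r$ there is $\rho'>0$ such that $F$ is definable in $\RG$ on $D(\theta+\delta,\rho')$.
\end{enumerate}
\end{defn}

By (S1), $F$ and its derivatives extend continuously to the closure of the domain. So $F$ has a Taylor series $\hat F\in\C[[x,y]]$ at the origin.

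\begin{lem}\label{lem:class}
Let $F\in\mathcal S_{\theta,m}$.
\begin{enumerate}
\item If $\hat F=0$, then $F=0$.
\item If $x_i$ divides $\hat F$, then $F/x_i\in\mathcal S_{\theta,m}$.
\item Write $y=(y',y_m)$, and suppose that $F(0,0,y_m)\not\equiv0$. Then near the origin $F$ has the same zeros as a monic polynomial in $y_m$ whose other coefficients lie in $\mathcal S_{\theta,m-1}$ and vanish at the origin.
\item For $i\ne j$, the substitution $x_i\mapsto x_ix_j$ sends $F$ into $\mathcal S_{\theta',m}$, where $\theta'$ is obtained by replacing $\theta_i$ with $\theta_i-\theta_j$. If $c\neq0$ and $\arg c=\theta_i-\theta_j$, then the substitution $x_i\mapsto x_j(c+y_{m+1})$ sends $F$ into $\mathcal S_{\theta'',m+1}$, where $\theta''$ is obtained by omitting $\theta_i$.
\end{enumerate}
\end{lem}

We check these properties at the end of the section. They give a finiteness statement for curves. Say that an ultrafilter on a set $Z\subseteq\C^{r+m}$ \textbf{tends to $0$ in the direction $\theta$} if it contains $Z\cap D(\theta,\rho)$ for every $\rho$.

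\begin{lem}\label{lem:ends}
Let $r\ge1$. Let $Z\subseteq D(\theta,\rho)$ be defined by a Boolean combination of equations from $\mathcal S_{\theta,m}$, and suppose that $Z$ has Hausdorff dimension at most $2$. Let $\mathcal U$ be an ultrafilter on $Z$ tending to $0$ in the direction $\theta$. Then there is $Z'\in\mathcal U$ such that every sequence in $Z'$ along which $x_1\cdots x_r\to0$ converges to the origin.
\end{lem}
\begin{proof}
We use induction on $(r,m)$, ordered lexicographically. Passing to a member of $\mathcal U$, we may assume that $Z=\{F_1=\dots=F_p=0,\ F_0\neq0\}$, where $F_0,\dots,F_p$ are nonzero germs. If $p=0$, then $Z$ is open. So $r=1$ and $m=0$, and there is nothing to prove. Assume that $p\ge1$.

Given $i\ne j$, the ratio $x_i/x_j$ has a limit $c\in\mathbb P^1$ along $\mathcal U$. If $c\neq0,\infty$, we make the substitution $x_i\mapsto x_j(c+y_{m+1})$. If $c=0$ we make the substitution $x_i\mapsto x_ix_j$, and if $c=\infty$ we exchange the roles of $i$ and $j$. Each substitution is biholomorphic away from $x_1\cdots x_r=0$, and $\mathcal U$ tends to $0$ in the new coordinates, in the direction given by Lemma \ref{lem:class}(4). The conclusion in the new coordinates implies the conclusion in the old ones. A substitution of the first kind lowers $r$, leaving it positive, and we finish by induction. So we may assume that only monomial substitutions occur.

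Any two monomials $x^\alpha,x^\beta$ become comparable for divisibility after finitely many of these. Indeed, suppose that $v=\alpha-\beta$ has entries of both signs. Choose $i$ with $v_i$ largest and $j$ with $v_j$ smallest. The substitution replaces one of $v_i,v_j$ by $v_i+v_j$, which lies strictly between them. So either $\max v-\min v$ decreases, or it is unchanged and the number of extreme entries decreases. Comparable monomials remain comparable.

By Lemma \ref{lem:class}(1), each $\hat F_a$ is nonzero. Consider it as a series in $x$ with coefficients in $\C[[y]]$. By Dickson's lemma it has finitely many minimal monomials. Once these are linearly ordered, we have $\hat F_a=x^{\alpha_a}H_a$ with $H_a(0,y)\neq0$, and this shape is preserved by further monomial substitutions. Dividing by $x^{\alpha_a}$ is allowed by Lemma \ref{lem:class}(2), and does not change $Z$. So we may assume that $F_a(0,y)\not\equiv0$ for all $a$.

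Since $F_1$ vanishes at the origin, we now have $m\ge1$. After a linear change in $y$, Lemma \ref{lem:class}(3) lets us replace each $F_a$ by a monic polynomial $W_a$ in $y_m$. All the roots of $W_1$ tend to $0$ as $(x,y')\to0$. So the projection of $Z$ to the $(x,y')$-space, taken near the origin, is defined by
\[
\exists y_m\in\C\quad W_1=\dots=W_p=0,\ W_0\ne0.
\]
By Chevalley's theorem, this is a Boolean combination of equations from $\mathcal S_{\theta,m-1}$. The projection has Hausdorff dimension at most $2$. Apply the inductive hypothesis to it and to the image of $\mathcal U$, and let $Z'$ be the preimage of the resulting set. If $x_1\cdots x_r\to0$ in $Z'$, then $(x,y')\to0$. Hence $y_m\to0$ as well, because $W_1=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alg}]
Call a subset of $C^\circ$ \emph{thin} if its closure in $(\mathbb P^1)^n$ has only finitely many points outside $\C^n$. Finite unions of thin sets are thin. Suppose that $C^\circ$ is not thin. Then there is an ultrafilter $\mathcal U$ on $C^\circ$ containing no thin set. It converges to a point $b\in(\mathbb P^1)^n$, and $b\notin\C^n$ because bounded sets are thin.

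We choose local coordinates at $b$, and signs $\epsilon_i$, as follows. If $b_i$ is finite, put $y_i=Z_i-b_i$, and choose $\epsilon_i$ so that $\phi_{\epsilon_i}$ is holomorphic at $b_i$. If $b_i=\infty$, put $x_i=1/Z_i$, and let $\theta_i$ be the limit of $\arg x_i$ along $\mathcal U$. Take $\epsilon_i=+$ if $-\theta_i\in(-\frac\pi2,\frac\pi2]$ modulo $2\pi$, and $\epsilon_i=-$ otherwise.

In the second case, $\phi_{\epsilon_i}$ has the expansion $\hat\phi$ in a sector around the direction $-\theta_i$. For small $\delta_i>0$, it is definable in a sector around $-\theta_i-\delta_i$, by Fact \ref{fact:RG}. Hence all the functions $\phi^{(l)}_{\epsilon_i}(Z_i)$ belong to $\mathcal S_{\theta,m}$, where $m$ is the number of finite coordinates of $b$. So do the terms $F^\epsilon_a$ and $G^\epsilon$, after multiplication by a monomial in $x$.

The set $Z=\{F^\epsilon_2=\dots=F^\epsilon_n=0,\ G^\epsilon\ne0\}\cap D(\theta,\rho)$ is a complex manifold of dimension one, and it contains $C^\circ\cap D(\theta,\rho)$. Lemma \ref{lem:ends} gives a member of $\mathcal U$ whose only limit point outside $\C^n$ is $b$. This is a contradiction.

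So $C^\circ$ is thin, and the closure of $C$ in $(\mathbb P^1)^n$ is obtained by adding finitely many points. It is analytic by the Remmert--Stein theorem, and algebraic by Chow's theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:class}]
(1) Choose a domain $D(\theta+\delta,\rho')$ on which $F$ is definable. The supremum of $|F|$ over its points of norm at most $s$ is a definable function of $s$. By Taylor's formula it is $O(s^N)$ for every $N$. Since $\RG$ is polynomially bounded, it is zero for small $s$. So $F$ vanishes on an open set, and hence everywhere.

(2) Take $i=1$. The restriction of $F$ to $x_1=0$ is a locally uniform limit of holomorphic functions. It satisfies (S1) and (S2) in the remaining variables, as limits of definable functions are definable. By (1) it is zero. Hence
\[
F/x_1=\int_0^1\frac{\partial F}{\partial x_1}(sx_1,x_2,\dots,x_r,y)\,ds,
\]
which satisfies (S1). Clearly $F/x_1$ satisfies (S2).

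(3) Choose a small closed disc in which $F(0,0,y_m)$ has no zero other than $0$. For small $(x,y')$, the power sums of the zeros of $F(x,y',\cdot)$ in this disc are the integrals of $y_m^k\,(\partial F/\partial y_m)/(2\pi\ii F)$ around its boundary. They are holomorphic and satisfy (S1). So the same is true of the coefficients of the monic polynomial with these zeros. The zeros tend to $0$ with $(x,y')$. Hence, given $\delta$, they lie in the domain provided by (S2) when $(x,y')$ is small enough. The zeros and their multiplicities are then definable, and so are the coefficients.

(4) Property (S1) follows from the chain rule. For (S2), note that rotating all the new $x$-variables through small positive angles rotates all the old ones through small positive angles. In the second substitution this is so at $y_{m+1}=0$, which suffices because $\rho'$ may depend on $\delta$.
\end{proof}

\section{Algebraic arguments}\label{sec:stokes}

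We now complete the proof of Proposition \ref{prop:main}, and so of Theorem A. On an algebraic curve, a relation can be read off from Stirling's series at a point at infinity. It is therefore satisfied both by $\phi_+$ and by $\phi_-$. Linearizing along their difference gives a linear relation among periodic functions, and the poles of these functions give the resonance.

\begin{proof}[Proof of Proposition \ref{prop:main}]
We may assume that $(\Gamma,z_i)_{i\le n}$ is a circuit. By Proposition \ref{prop:alg}, the $z_i$ are the coordinates on an irreducible algebraic curve $C$. Then each $\dd z_i$ is a multiple of $\dd z_1$, and $\dd z_1$ is not in the span of the contact forms. So a subfamily of $(\phi_{\epsilon_i},z_i)_i$ is dependent exactly when its functions $\phi^{(l)}_{\epsilon_i}(z_i)$ are algebraically dependent over $\C(C)$. Such an algebraic relation holds on all of $C$, by analytic continuation.

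Choose a branch of $C$ at infinity, with local parameter $t$, and let $E=\C(\{t\})$ be the field of convergent Laurent series. Let $J\neq\emptyset$ be the set of $j$ such that $z_j$ has a pole at $t=0$. For $i\notin J$, the $\phi^{(l)}_{\epsilon_i}(z_i)$ lie in $E$, and by minimality they are algebraically independent over $\C(C)$. Substituting them into a relation therefore leaves a nontrivial relation. So, for every $\epsilon$, the functions $\phi^{(l)}_{\epsilon_j}(z_j)$ with $j\in J$ are algebraically dependent over $E$.

\smallskip

\emph{The ideal of relations.} Call a ray from the origin of the $t$-plane \emph{regular} if none of the $z_j$, $j\in J$, has an imaginary limiting direction along it. All but finitely many rays are regular. Given a regular ray, let $\epsilon_j$ be the sign of $\operatorname{Re}z_j$ along it near $0$, and put
\[
y=\bigl(y_{j,l}\bigr)_{j\in J,\ l\ge0},\qquad y_{j,l}=\phi^{(l)}_{\epsilon_j}(z_j).
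\]
These functions are meromorphic on a punctured disc, and $E(y)$ is closed under $d/dt$. Along the ray, each element of $E[y]$ has an asymptotic expansion in $\C((t))$, and is definable in $\RG$ near $0$. By polynomial boundedness, it vanishes if its expansion does. So we have an embedding of differential fields $E(y)\to\C((t))$ over $E$, sending $y_{j,l}$ to $\hat\phi^{(l)}(z_j)$. In particular, the ideal $I\subseteq E[Y]$ of polynomials vanishing at $y$ is \emph{the same for all regular rays}. We have seen that $I\ne0$.

Take a nonzero $Q\in I$ of least total degree. It involves some variable $Y_{j_0,l_0}$, and then $\partial Q/\partial Y_{j_0,l_0}\notin I$. Choose two regular rays for which the signs $\epsilon_{j_0}$ are opposite, and let $y$ and $\tilde y$ be the corresponding tuples. By \eqref{eq:jump},
\[
\tilde y=y+\Delta,\qquad \Delta_{j,l}=\sigma_j\,h^{(l)}(z_j),\qquad \sigma_j\in\{0,1,-1\},\quad\sigma_{j_0}\ne0.
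\]
Let $J_0$ be the set of $j\in J$ with $z_j\in\Q z_{j_0}+\Q$. For a suitable integer $N\geq1$ and $\zeta=z_{j_0}/N$, we can write $z_j=a_j\zeta+r_j$ for $j\in J_0$, with $a_j\in\Z\setminus\{0\}$ and $r_j\in\Q$.

\smallskip

\emph{Linearization.} The polar parts of $\zeta$ and of the $z_j$ generate a free abelian group. Let $p_1,\dots,p_s$ be a basis, and put $v_a=e^{2\pi\ii p_a}$. Then
\[
q:=e^{2\pi\ii\zeta}=u\,v^{\chi},\qquad q_j:=e^{2\pi\ii z_j}=u_j\,v^{\chi_j},
\]
with $u,u_j\in E^\times$ and $\chi,\chi_j\in\Z^s\setminus\{0\}$. Let $\mathcal F=E(y)$. The $v_a$ are algebraically independent over $\mathcal F$. Otherwise, by the Kolchin--Ostrowski theorem \cite{Kol68}, a nontrivial monomial in $v$ would lie in $\mathcal F$. Its logarithmic derivative has a pole of order at least two, which is impossible for an element of $\C((t))$.

It follows that the ideal $I'\subseteq E(v)[Y]$ of polynomials vanishing at $y$ is generated by $I$. Since $h(z_j)=-4\pi^2q_j/(q_j-1)^2$, the entries of $\Delta$ lie in $E(v)$. For each $P\in I$ we have $P(y+\Delta)=P(\tilde y)=0$, that is, $P(Y+\Delta)\in I'$. So the translation $Y\mapsto Y+\Delta$ maps $I'$ into itself. Iterating, we get $Q(y+\nu\Delta)=0$ for all $\nu\in\N$, and hence identically in $\nu$. The coefficient of $\nu$ gives
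\begin{equation}\label{eq:lin}
\sum_{j\in J}\sum_l c_{j,l}\,h^{(l)}(z_j)=0,\qquad c_{j,l}=\sigma_j\frac{\partial Q}{\partial Y_{j,l}}(y)\in\mathcal F,\qquad c_{j_0,l_0}\neq0.
\end{equation}

\smallskip

\emph{Poles.} We read \eqref{eq:lin} as an identity of rational functions of $v$, on the $s$-dimensional torus over the algebraic closure of $\mathcal F$. The summand of index $j$ has poles only along $\{q_j=1\}$. The summands with $j\in J_0$ add up to $R(q)$, where $R$ is a rational function over $\mathcal F$ whose nonzero finite poles are roots of unity.

Suppose that $R$ has a pole at a root of unity $\lambda$. Then the hypersurface $\{q=\lambda\}$ must share a component with $\{q_j=1\}$ for some $j\in J\setminus J_0$. This forces $a\chi=b\chi_j$ for some nonzero integers $a,b$. Then $q^a/q_j^b$ is constant on the torus, and on the common component it equals $\lambda^a$. So $e^{2\pi\ii(a\zeta-bz_j)}=\lambda^a$, and $a\zeta-bz_j\in\Q$. This contradicts $j\notin J_0$.

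Hence $R$ has no nonzero finite pole. Let $l$ be maximal such that $c_{j,l}\ne0$ for some $j\in J_0$. At a point $x_0\in A_j$, the function $h^{(l)}(a_jx+r_j)$ has leading term $(-1)^l(l+1)!\,a_j^{-l-2}(x-x_0)^{-l-2}$, and it is holomorphic outside $A_j$. The coefficient of $(x-x_0)^{-l-2}$ in $R(e^{2\pi\ii x})$ must vanish, so
\[
\sum_{j\in J_0}c_{j,l}\,a_j^{-l-2}\,\mathbf 1_{A_j}(x_0)=0\qquad\text{for all }x_0\in\C.
\]
Thus the $\mathbf 1_{A_j}$, $j\in J_0$, are linearly dependent over $\mathcal F$, and therefore over $\Q$. The family is resonant.
\end{proof}

\section{Local definability}\label{sec:def}

In this section we prove Theorems B and C. We now take $\M$ to be the field of meromorphic germs at $0\in\C$, with coordinate $t$, and $\partial=d/dt$. Proposition \ref{prop:main} applies to germs, by choosing representatives. The link with definability is that the operations which generate $\mathcal C$ create no new contact forms.

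\begin{lem}\label{lem:chain}
Let $\mathcal A$ be a family of holomorphic functions of one variable, closed under Schwarz reflection. Let $W$ be the span of the forms $\omega_l(g,u)$, where $g\in\mathcal A$ and $u$ is a nonconstant holomorphic germ with $u(0)$ in the domain of $g$. If $a\in\C$ and $f\in\mathcal C_a$, then $\omega_0(f,a+t)\in W$.
\end{lem}
\begin{proof}
For a holomorphic germ $F$ at $a\in\C^n$, and a tuple $u$ of holomorphic germs with $u(0)=a$, put
\[
\Theta_F(u)=\dd\bigl(F(u)\bigr)-\sum_i\frac{\partial F}{\partial z_i}(u)\,\dd u_i.
\]
Call $F$ \emph{admissible} if $\Theta_H(u)\in W$ for every $u$ and every partial derivative $H$ of $F$, including $F$ itself. Polynomials and germs from $\mathcal A$ are admissible, and so are derivatives of admissible germs. The identity
\[
\Theta_{F\circ G}(u)=\Theta_F(G(u))+\sum_i\frac{\partial F}{\partial z_i}(G(u))\,\Theta_{G_i}(u)
\]
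shows that admissibility is preserved by composition, and in particular by sums, products and inverses of units.

If $\varphi$ is the implicit function of an admissible $F$, the same identity applied to $F(z',\varphi(z'))=0$ gives $\Theta_\varphi(u)\in W$. The derivatives of $\varphi$ are rational in the derivatives of $F$ along its graph, with nonvanishing denominators. So $\varphi$ is admissible.

Next let $H=F/(z_n-a_n)$, with $F$ admissible. If $u_n\not\equiv a_n$, we use that the derivatives of $H$ are polynomials in $1/(z_n-a_n)$ and the derivatives of $F$. If $u_n\equiv a_n$, then $\dd u_n=0$, and we use that on the hyperplane $z_n=a_n$ each derivative of $H$ is a constant multiple of a derivative of $F$. So $H$ is admissible.

Finally, Schwarz reflection commutes with the other operations and preserves $\mathcal A$. So it is not needed to generate $\mathcal C$, and every germ in $\mathcal C$ is admissible.
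\end{proof}

Let $W_{\exp}$ be the span of all the forms $\eta(w)$, for $w$ a holomorphic germ. It is a torsion $\mathcal R$-module.

\begin{lem}\label{lem:basis}
Let $z_1,\dots,z_p$ be nonconstant holomorphic germs, and let $z_1,\dots,z_n$ be a maximal nonresonant subfamily. Then the span $W'$ of the $\omega_l(\Gamma,z_i)$ with $i\le n$ is a free $\mathcal R$-module, and $\omega_l(\Gamma,z_i)\in W'+W_{\exp}$ for all $i\le p$ and all $l$.
\end{lem}
\begin{proof}
Freeness is Proposition \ref{prop:main}. For $i>n$, the family $z_1,\dots,z_n,z_i$ has a resonance in which $z_i$ occurs with a nonzero coefficient. The logarithmic differential of the identity in Lemma \ref{lem:gauss} shows that
\[
\sum_j e_j\sgn(a_j)\,\frac{\omega_0(\Gamma,z_j)}{\Gamma(z_j)}\in W_{\exp}.
\]
This gives the claim for $l=0$, and the rest follows from \eqref{eq:lie}.
\end{proof}

\begin{proof}[Proof of Theorem B]
The reflection formula shows that $\sin\pi z$ is definable in $\R_{\{\Gamma\}\upharpoonright}$ on a small box. Hence so is $\exp$, and by the addition formula it is definable on every bounded box. This proves one implication.

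Conversely, suppose that $f$ is definable in $\R_{\{\Gamma\}\upharpoonright}$ on an open set. By Wilkie's theorem \cite[Theorem 1.10]{Wil08}, with the parameters added as constant functions, the germ of $f$ at some point belongs to the sheaf $\mathcal C$ generated by $\Gamma$. After a translation, we may assume that this point is $0$. By Lemmas \ref{lem:chain} and \ref{lem:basis}, $\omega_0(f,t)\in W'+W_{\exp}$ for some free module $W'$. Since $\omega_0(f,t)$ is torsion, it lies in $W_{\exp}$. So there are germs $w_1,\dots,w_m$ such that $\dd f$ lies in the span of $\dd t,\eta(w_1),\dots,\eta(w_m)$.

Let $V$ be the Zariski closure of the curve $(t,f,w,e^w)$. Let $X$ be an irreducible component of the analytic set
\[
\{(T,Y,Z):\ (T,Y,Z,e^Z)\in V\}
\]
containing the curve $(t,f,w)$. The image of $X$ is Zariski dense in $V$, so the field $\C(t,f,w,e^w)$ embeds in the field of meromorphic functions on $X$. Local vector fields on the smooth part of $X$ annihilate the forms $\eta$. So any such field which kills $T$ also kills $Y$. Therefore the projection of $X$ to the $(T,Y)$-plane has complex rank at most one.

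The part of $X$ in a bounded box is definable in $\R_{\{\exp\}\upharpoonright}$: it is the closure of a union of connected components of the regular locus of a definable analytic set. Its projection is thus a definable set of real dimension at most two, containing a piece of the graph of $f$. By cell decomposition, some nonempty open piece of this graph is open in a cell. So $f$ is definable on a nonempty open set.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that the germ of $\Gamma(1+z)$ belongs to $\mathcal C_0$, and put $z_0=1+t$. Each derivative of $g$ is a polynomial in $z$ and the $\Gamma^{(l)}(1+z^2)$. So, by Lemma \ref{lem:chain}, the form $\omega_0(\Gamma,z_0)$ lies in the span of the $\omega_l(\Gamma,z_i)$ for finitely many nonconstant germs
\[
z_i=1+u_i^2,\qquad |u_i(0)|<1.
\]
Let $z_1,\dots,z_n$ be a maximal nonresonant subfamily of these. By Lemma \ref{lem:basis}, $\omega_0(\Gamma,z_0)$ lies in $W'$ modulo torsion. Hence $(\Gamma,z_i)_{0\le i\le n}$ is dependent.

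By Proposition \ref{prop:main} there is a resonance, and $z_0$ must occur in it with a nonzero coefficient. In the notation of Definition \ref{def:res}, we have $\zeta(0)\in A_0$, because $z_0(0)=1$. So $\zeta(0)\in A_i$ for some other index $i$ in the resonance. This means that $1+u_i(0)^2$ is an integer, which forces $u_i(0)=0$. But then $z_i'(0)=0$, whereas $z_i$ is a nonconstant affine function of $z_0=1+t$. This contradiction proves the theorem.
\end{proof}

\end{document}
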